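\documentclass[12pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{question}{Question}
\newtheorem*{theononumber}{Theorem}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\crn}{\operatorname{cr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\begin{document}
\title{Note on the growth of distortion with the crossing number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\pagestyle{plain}
\begin{abstract}
We prove that the largest distortion of a knot with at most $n$ crossings has order $n$. This rate is attained by hyperbolic knots and by cables of connected sums.
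\end{abstract}
\maketitle

\section{Introduction}
Gromov~\cite{GLP} attached to every rectifiable simple closed curve $\gamma\subset\R^3$ its distortion
\begin{align*}
\delta(\gamma)=\sup_{x\neq y\in\gamma}\frac{d_\gamma(x,y)}{|x-y|},
\end{align*}
where $d_\gamma$ is the distance measured along $\gamma$. Taking the infimum over all rectifiable representatives of a tame knot $K$ gives an invariant $\delta(K)$. Complicated knots can have small distortion. For instance, $\delta$ is bounded on the connected sums of arbitrarily many trefoils, see~\cite[Section~4]{GG}. Whether it is bounded on all knots was asked in~\cite{Gr} and decided by Pardon.

\begin{theononumber}[\cite{Pa}]
The torus knot $T_{p,q}$ has distortion at least $\min(p,q)/160$. A $p$-strand cable of a nontrivial knot has distortion at least $p/160$.
\end{theononumber}

Further lower bounds are due to Gromov and Guth~\cite{GG}, to Blair, Campisi, Taylor and Tomova~\cite{BCTT}, and to Vasudevan~\cite{Va}, who poses the problem of estimating $\delta(K)$ for a general knot. We consider its extremal form: how large can $\delta(K)$ be if the crossing number $\crn(K)$ is at most $n$? Pardon's theorem for $T_{p,p+1}$ gives distortion of order $\sqrt n$, and we know of no faster growth in the literature. The obvious candidates for linear growth, the knots $T_{2,q}$, were ruled out by Studer~\cite{St}, who embedded them with distortion $O(q/\log q)$. In the other direction, distortion is at most a constant times ropelength~\cite{KS}, which is $O(n\log^5n)$ by a theorem of Diao, Ernst, Por and Ziegler~\cite{DEPZ}. We improve both bounds until they meet.

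\begin{thm}\label{T1}
There are constants $c,C>0$ such that
\begin{itemize}
\item[(a)] every nontrivial knot $K$ satisfies $\delta(K)\leq C\crn(K)$;
\item[(b)] for every $n\geq4$ there is a hyperbolic knot $K$ with $\crn(K)\leq n$ and $\delta(K)\geq cn$.
\end{itemize}
\end{thm}

The method behind part (b) also applies to satellites. Pardon's bound for cables grows with the number of strands. The next one grows with the companion, and two strands are enough.

\begin{thm}\label{T2}
There is a constant $c>0$ with the following property. Let $J$ be a connected sum of $n$ nontrivial knots, and let $K$ be a satellite of $J$ with winding number $w$, where $|w|\geq2$. Then $\delta(K)\geq cn$.
\end{thm}

The sum of $n$ trefoils has a $2$-cable with at most $12n+1$ crossings. By the two theorems this cable has distortion of order exactly $n$, while its companion has bounded distortion. In particular Theorem~\ref{T2} is sharp, and it fails for $w=1$. There is also a consequence for surfaces, whose distortion is defined by the same formula with their inner metric.

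\begin{cor}\label{C}
Let $K$ be as in Theorem~\ref{T2}. Every smooth torus in $\R^3$ that bounds a solid torus with core $K$ has distortion at least $cn$.
\end{cor}

\section{Acknowledgments}
Several ideas below are borrowed. Recursive planar separators were applied to knots in~\cite{DEPZ}. Divisions into pieces with few boundary circles go back to~\cite{Fr,FR}, and three-dimensional layouts built from separators appear in~\cite{LR}. Bounding distortion through a $1$-Lipschitz function that grows in proportion to arclength is the estimate used for the logarithmic spiral in~\cite{St}. For the lower bound, passing to a smallest scale and choosing spheres by averaging are techniques of Pardon~\cite{Pa}, and decompositions of space adapted to a curve are used in~\cite{GG}. The cocycles in the proof of Theorem~\ref{T2} are the usual bending cocycles.

\section{Proof}
For the upper bound we draw a diagram with total length $O(n)$ on a sphere that has a collar of fixed width, and we let the height of the knot above the sphere grow in proportion to arclength. Strands may then be drawn arbitrarily close together, because their heights separate them. For the lower bound we take a curve of distortion $D$ that runs at least twice around a handlebody. We cover $S^3=\R^3\cup\{\infty\}$ by eighteen sets, each made of $O(D)$ balls and each missing some loop around the handlebody. Such a cover limits the twisted cohomology of the complement of the handlebody.

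All constants implied by $O(\cdot)$ are absolute. We begin with a fact about arcs on surfaces.

\begin{lem}\label{arcs}
Let $P$ be a compact connected oriented Riemannian surface of genus zero with nonempty boundary. There is a constant $C_P$ with the following property. Let $Q$ be an oriented surface homeomorphic to $P$, with finitely many disjoint proper arcs. Then every orientation preserving homeomorphism $\partial Q\to\partial P$ extends to a homeomorphism $Q\to P$ that takes each arc to a piecewise smooth arc of length at most $C_P$.
\end{lem}

\begin{proof}
Two regions of $Q$ that are adjacent along one of the arcs meet a common boundary circle. So if $\partial Q$ is disconnected, some region meets two boundary circles, and we can join these by a new arc in that region. Repeating this, we cut $Q$ into a disc along arcs disjoint from the given ones.

Up to orientation preserving homeomorphisms that preserve each boundary circle, $P$ has finitely many such cut systems. Fix a representative of each, together with a piecewise smooth Lipschitz parametrization of the cut surface by a round disc. Map $Q$ to $P$, matching the boundary circles as prescribed, so that the cut system goes to one of the representatives. The given arcs become disjoint arcs in the round disc, and we straighten them to chords. Their lengths are now bounded in terms of $P$. Finally, in a fixed collar of $\partial P$, interpolate linearly between lifts of the boundary map just obtained and of the prescribed one. The lifts can be chosen to differ by at most two turns, so each arc gains a bounded length.
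\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(a)]
Let $G\subset S^2$ be a diagram of $K$ with $n\geq1$ crossings. A \emph{piece} is a compact connected subsurface $R\subset S^2$ with at most five boundary circles, which are transverse to $G$ and avoid the crossings. The \emph{wires} of $R$ are the arcs into which the crossings cut $G\cap R$, and the \emph{size} $e(R)$ is their number. If $R$ contains $j$ crossings, then
\begin{equation}\label{size}
e(R)=2j+\tfrac12|G\cap\partial R|.
\end{equation}

\step{Step 1: Splitting a piece.} We claim that there are constants $e_0,C_1$ such that every piece $R$ of size $e\geq e_0$ has in its interior at most four disjoint pieces $R_i$ that contain all its crossings and satisfy
\begin{equation}\label{split}
e(R_i)\leq\tfrac34e,\qquad \sum_ie(R_i)\leq e+C_1\sqrt e.
\end{equation}
We use Miller's separator theorem~\cite{Mi}: a triangulation of $S^2$ with $N$ nonnegatively weighted vertices has a simple cycle of length $O(\sqrt N)$ such that the vertices strictly on either side carry at most $2/3$ of the total weight.

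Collapse each boundary circle of $R$ to a point, called a hole. The holes, the crossings and two new points on each wire are the vertices of a simple graph on a sphere. There are $O(e)$ of them. Extend this graph to a triangulation with the same vertices, and give weight one to one of the new points on each wire and weight zero to all other vertices. Push the edges of Miller's cycle into adjacent faces, and perturb it near those of its vertices that are not holes. We get a simple closed curve $\sigma$ that may pass through holes, and otherwise crosses $G$ transversally in $O(\sqrt e)$ points, none of them a crossing.

The two sides of $\sigma$, slightly shrunk, give two disjoint connected surfaces in the interior of $R$. Each has one boundary circle along $\sigma$ and one for every hole strictly on its side. Each has at most $\frac23e+O(\sqrt e)$ wires, and together they have $e+O(\sqrt e)$. If one of them has six boundary circles, cut it again in the same way, now with weight one on each hole and zero elsewhere. This adds $O(\sqrt e)$ wires and leaves two parts with at most $4+1$ boundary circles each. The claim follows.

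\step{Step 2: A hierarchy of pieces.} Fix an integer $M\geq e_0$ with $\exp(8C_1/\sqrt M)\leq2$, so large that a ball of some radius $\kappa<\sqrt M$ has $32M$ disjoint closed unit balls in its interior. This is possible because a radius of order $M^{1/3}$ suffices. Starting with $S^2$, which has size $2n$, split every piece of size greater than $M$. This produces a finite tree of pieces.

Let $R$ be a piece in the tree and let $\mathcal A$ be a family of pieces of the subtree rooted at $R$, none an ancestor of another. Suppose that all their proper ancestors in this subtree have size greater than $r$. Then
\begin{equation}\label{total}
\sum_{R'\in\mathcal A}e(R')\leq e(R)\exp(8C_1/\sqrt r).
\end{equation}
Indeed, divide the size of each piece by the product of $1+C_1/\sqrt{e(R'')}$ over its proper ancestors $R''$ in the subtree. By~\eqref{split}, the sum of these quotients does not increase when a piece is replaced by its children. For a member of $\mathcal A$, the sizes of the ancestors exceed $r,\frac43r,(\frac43)^2r,\dots$, so the product is at most $\exp(8C_1/\sqrt r)$.

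For $k\geq1$ let $\cP_k$ consist of the maximal pieces in the tree of size at most $M^k$. We stop at the first $k$ with $\cP_k=\{S^2\}$. Let $\cP_0$ consist of small discs around the crossings. After shrinking pieces that occur on several levels, each member of $\cP_{k-1}$ lies in the interior of a member of $\cP_k$. Let $b_k$ be the number of points of $G$ on the boundaries of the members of $\cP_k$. Then $b_0=4n$. For $k\geq1$, equations~\eqref{size} and~\eqref{total} give $2n+b_k/2\leq2n\exp(8C_1M^{-k/2})$. Thus for all $k$
\begin{equation}\label{bk}
b_k=O(nM^{-k/2}).
\end{equation}

Moreover, each $R\in\cP_k$ contains at most $32M$ members of $\cP_{k-1}$. For $k=1$ this follows from~\eqref{size}. For $k\geq2$ put $r=M^{k-1}$. Among the pieces of the subtree rooted at $R$ with size in $((\frac43)^jr,(\frac43)^{j+1}r]$, where $j\geq0$, none is an ancestor of another. By~\eqref{total} there are at most $2M(\frac34)^j$ of them. So at most $8M$ pieces of the subtree have size greater than $r$, and each has at most four children.

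\step{Step 3: A short drawing on a sphere with a wide collar.} Mark five disjoint round discs, called ports, on the unit sphere, and copy them to every round sphere by translation and scaling. Let $\Omega$ be a ball of radius $\kappa$ with the interiors of $32M$ disjoint closed unit balls removed from its interior. For every family of disjoint nonempty sets of ports of $\partial\Omega$, choose disjoint smooth thickened trees in $\Omega$, one for each set, meeting $\partial\Omega$ exactly in the ports of that set. Near a port we require the thickened tree to be the radial cone over the port. Its boundary minus the ports is a surface of genus zero, which we orient by the outward normal. These finitely many systems of surfaces are our \emph{models}. In the same way choose one more model in the unit ball, a disc bounded by the first port. On it draw two proper arcs that cross once, as perpendicular segments in a flat part of the disc.

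Working down the hierarchy, assign to each $R\in\cP_k$ a ball $B_R$ of radius $\kappa^k$. For $k\geq1$, the members of $\cP_{k-1}$ in $R$ receive distinct inner balls of the copy of $\kappa^{k-1}\Omega$ in $B_R$. Assign the boundary circles of $R$ to distinct ports of $B_R$.

Map each disc of $\cP_0$ to the last model, preserving orientation and taking $G$ to the two arcs. Map all remaining boundary circles to the boundaries of their ports, respecting orientations. For $R\in\cP_k$ with $k\geq1$, remove from $R$ the interiors of the members of $\cP_{k-1}$. The components of what is left have genus zero and meet $G$ in disjoint arcs. They determine a family of sets of ports, hence a model. By Lemma~\ref{arcs} we can map them to this model, scaled by $\kappa^{k-1}$, so that the boundary maps are extended and every arc has length $O(\kappa^k)$.

These maps form a homeomorphism from $S^2$ to a smooth embedded sphere $\Sigma\subset\R^3$, and we now regard $G$ as a curve on $\Sigma$. There are $(b_k+b_{k-1})/2$ arcs on level $k$. By~\eqref{bk} and $\kappa<\sqrt M$, the length of $G$ is
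\begin{align*}
\Lambda=O\Big(n+\sum_{k\geq1}\kappa^k(b_k+b_{k-1})\Big)=O(n).
\end{align*}
In a ball of fixed radius around any of its points, $\Sigma$ agrees with one of finitely many compact smooth surfaces, enlarged by a factor at least one. These are the models, prolonged by cones across their ports. So $\Sigma$ has an embedded normal collar whose width is bounded below by an absolute constant. After scaling by an absolute factor, we still have $\Lambda=O(n)$, and the normal collar of radius $100$ is embedded. We may also assume that in the ball of radius $100$ around each crossing, $\Sigma$ is a flat disc and $G$ consists of two perpendicular diameters.

\step{Step 4: The curve.} Parametrize $G$ by arclength as $g\colon[0,\Lambda]\to\Sigma$, starting on one of these diameters at distance $20$ from the crossing. We define a function $h$ by making two changes to $t\mapsto t/\Lambda$. On $[\Lambda-1,\Lambda]$ we let it descend linearly to zero. For each time $t_0$ at which $g$ passes over a crossing, we add $\max(0,3-|t-t_0|)$. With $\nu$ a unit normal of $\Sigma$, put
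\begin{align*}
\gamma(t)=g(t)+h(t)\,\nu(g(t)).
\end{align*}
Since $0\leq h\leq4$ and $|h'|\leq2$, this closed curve is $4$-Lipschitz. We claim that the length of the shorter arc between the parameters $s$ and $t$ is at most $8\Lambda|\gamma(s)-\gamma(t)|$. This is clear if $|\gamma(s)-\gamma(t)|\geq1/2$, so assume the contrary.

Suppose first that $h$ was changed at neither $s$ nor $t$. The distance to $\Sigma$ is $1$-Lipschitz and equals $h$ along $\gamma$. Hence $|\gamma(s)-\gamma(t)|\geq|s-t|/\Lambda$, and the claim follows.

Otherwise $g(s)$ and $g(t)$ lie in the flat disc around one crossing, and $|g(s)-g(t)|\leq|\gamma(s)-\gamma(t)|<1/2$. If they lie on the same diameter, the arc between $s$ and $t$ has length at most $4|g(s)-g(t)|$, as desired. If they lie on different diameters, both are within $1/2$ of the crossing. Then one height is at least $5/2$ and the other is at most $1$, a contradiction.

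So $\gamma$ is embedded and $\delta(\gamma)\leq8\Lambda=O(n)$. It lies in the collar of a smooth sphere, over the given diagram and with the given overpasses. Therefore it represents $K$ or its mirror image, and these have the same distortion.
\end{proof}

All our lower bounds come from the following statement. Its hypotheses are invariant under homeomorphisms of $S^3$, so they hold for every representative of a knot type once they hold for one.

\begin{prop}\label{P}
Let $U\subset S^3$ be a tame handlebody of genus one or two, and let $U_0\subset U$ be open in $S^3$. Call a loop in $U_0$ \emph{essential} if its class in $H_1(U;\Z)$ is nonzero. Let $\cE$ be a local system of $d$-dimensional complex vector spaces on $E=S^3\setminus U$, and let $\gamma\subset U_0\cap\R^3$ be a rectifiable simple closed curve. Suppose that
\begin{itemize}
\item[(i)] $\gamma$ is essential, and its class in $H_1(U_0;\Z)$ is divisible by an integer $w\geq2$;
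\item[(ii)] for every essential loop $\ell$, the system $\cE$ extends to a local system $\cE_\ell$ on $S^3\setminus\ell$.
\end{itemize}
Then $\dim H^1(E;\cE)=O(d\,\delta(\gamma))$.
\end{prop}

\begin{proof}
Let $D=\delta(\gamma)\geq1$, which we may assume finite, and let $L$ be the length of $\gamma$. We say that a compact set \emph{blocks} if it meets every essential loop.

\step{Step 1: Two blocking sets.} Let $Y$ and $Z$ be disjoint compact sets. Suppose that two points $p,q$ divide $\gamma$ into a closed arc missing $Y$ and a closed arc missing $Z$. We claim that $Y$ and $Z$ do not both block. Consider the Mayer--Vietoris sequence
\begin{align*}
H_1(U_0\setminus Y)\oplus H_1(U_0\setminus Z)\longrightarrow H_1(U_0)\overset{\partial}{\longrightarrow}H_0\big(U_0\setminus(Y\cup Z)\big).
\end{align*}
The last group is free abelian on the components, and $\partial[\gamma]=\pm([p]-[q])$. This element is divisible by $w$, so it is zero. Thus $[\gamma]$ is a sum of classes of loops each of which misses $Y$ or $Z$. One of these loops is essential, which proves the claim.

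\step{Step 2: Choosing the scale.} For an arc $I\subset\gamma$ of length $|I|$, let $N(I)$ be its closed $|I|/D$-neighborhood in $\R^3$. There are two disjoint essential loops, so sets of small diameter do not block. Hence there is a least $j\geq4$ such that $N(I)$ does not block for any arc $I$ of length $2^{-j}L$. Rescale so that $2^{-j}L=D$. Then the closed $1$-neighborhood of an arc of length $D$ never blocks.

If $j=4$, put $A=\gamma$ and $Y=\emptyset$. If $j\geq5$, some arc $I_0$ of length $2D$ has a closed $2$-neighborhood $Y$ that blocks. In this case let $A$ be the arc of length $16D$ with the same midpoint as $I_0$. By the definition of $D$,
\begin{equation}\label{near}
\text{every point of $\gamma$ within distance $3$ of $I_0$ is interior to $A$.}
\end{equation}
In both cases $A$ is a union of arcs $I_1,\dots,I_{16}$ of length $D$.

\step{Step 3: A cover by balls.} Let $\phi(x)=\max(1,\dist(x,A))$, a $1$-Lipschitz function, and let $Q$ be the closed ball of radius $100D$ around a point of $A$. Choose a maximal set of points $x_i\in Q$ such that the open balls $B(x_i,\phi(x_i)/100)$ are disjoint. By maximality, every point of $Q$ is within $\frac2{99}\phi(x_i)$ of some $x_i$. So for any radii $r_i\in[\phi(x_i)/20,\phi(x_i)/10]$, the open balls $B_i=B(x_i,r_i)$ together with $B_\infty=S^3\setminus Q$ cover $S^3$.

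If two of the closed balls $\overline B(x_i,\phi(x_i)/10)$ meet, their radii differ by a factor of at most $11/9$. By comparing volumes, each of them meets $O(1)$ others. The $2^{k+2}$-neighborhood of $A$ is covered by $O(1+D/2^k)$ balls of radius $5\cdot2^k$. So, again by volume, $O(1+D/2^k)$ of the points satisfy $2^k\leq\phi(x_i)<2^{k+1}$. Summing over $1\leq2^k\leq100D$ shows that there are $O(D)$ balls. Therefore
\begin{equation}\label{pairs}
\text{only $O(D)$ pairs among the balls $B_i,B_\infty$ intersect,}
\end{equation}
and each of these intersections is connected.

Call $B_i$ \emph{near} if $\dist(x_i,A)\leq1$. For a near ball, the coarea inequality lets us choose $r_i\in[1/20,1/10]$ so that $|\gamma\cap\partial B_i|$ is at most $20$ times the length of $\gamma\cap\overline B(x_i,1/10)$. The part of $\gamma$ within distance $2$ of $A$ has length at most $20D$, and the balls have bounded overlap. Hence
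\begin{equation}\label{count}
\sum_{B_i\text{ near}}|\gamma\cap\partial B_i|=O(D).
\end{equation}
For the other balls take $r_i=\phi(x_i)/10$.

We sort the balls into eighteen groups, with unions $X_0,\dots,X_{17}$. If $\dist(x_i,A)\leq1/2$, put $B_i$ into one group $k\in\{1,\dots,16\}$ with $\dist(x_i,I_k)\leq1/2$. The remaining balls have closures disjoint from $A$. Those whose closures meet $Y$ form group $0$. All others, including $B_\infty$, form group $17$. We check that
\begin{equation}\label{good}
\text{$X_k$ misses an essential loop, and $\gamma\cap X_k$ has $O(D)$ components.}
\end{equation}

\textit{Case 1: $1\leq k\leq16$.} Here $X_k\subset N(I_k)$, which does not block. The boundary of $X_k$ lies on the boundaries of near balls, so~\eqref{count} bounds the number of components.

\textit{Case 2: $k=0$.} A ball of this group satisfies $\dist(x_i,I_0)\leq2+\phi(x_i)/10$. Thus $\phi(x_i)\leq20/9$, and the ball lies within distance $3$ of $I_0$. It misses $A$, so by~\eqref{near} it misses $\gamma$. Hence $X_0$ misses the essential loop $\gamma$.

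\textit{Case 3: $k=17$.} The closure $Z$ of $X_{17}$ is disjoint from $A$ and from $Y$. If $j=4$, it misses $\gamma$. If $j\geq5$, the closure of $\gamma\setminus A$ misses $Y$ by~\eqref{near}. Since $Y$ blocks, Step~1 shows that $Z$ does not. Next, a point of $\gamma\cap\partial X_{17}$ lies neither in $X_{17}$ nor in $X_0$. So it lies in one of $X_1,\dots,X_{16}$, within distance $3/5$ of $A$. A ball that is not near stays at distance at least $9/10$ from $A$, as does $B_\infty$. The point therefore lies on the boundary of a near ball, and~\eqref{count} applies again.

\step{Step 4: Cohomology of one set.} We use the following standard fact. For a local system of rank $d$ on a manifold with a finite open cover $O_1,O_2,\dots$,
\begin{equation}\label{cech}
\dim\ker\Big(H^1\big(\textstyle\bigcup_aO_a\big)\to\bigoplus_aH^1(O_a)\Big)\leq d\sum_{a<b}|\pi_0(O_a\cap O_b)|.
\end{equation}
Indeed, the kernel is the first \v Cech cohomology of the cover, a subquotient of $\bigoplus_{a<b}H^0(O_a\cap O_b)$.

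Let $V$ be the union of $U$ and an open outer collar. Then $V$ and $E$ form an open cover of $S^3$, and $V\cap E$ is homotopy equivalent to $\partial U$. Put
\begin{align*}
H=\operatorname{im}\big(H^1(S^3\setminus\gamma,V\setminus\gamma;\cE_\gamma)\to H^1(S^3\setminus\gamma;\cE_\gamma)\big).
\end{align*}
By excision the relative group is $H^1(E,V\cap E;\cE)$. So the restriction of $H$ to $E$ is the kernel of $H^1(E;\cE)\to H^1(V\cap E;\cE)$, and
\begin{equation}\label{H}
\dim H\geq\dim H^1(E;\cE)-4d.
\end{equation}

Let $X$ be one of the sets $X_k$. We claim that the restriction $H\to H^1(X\setminus\gamma;\cE_\gamma)$ has rank $O(dD)$. Let $W$ be the union of those components of $X\cap V$ that meet $\gamma$. By~\eqref{good} there are $O(D)$ of them. Let $X'$ be the union of $X\cap E$ and the other components of $X\cap V$. The sets $W$ and $X'$ are open, and
\begin{align*}
X=X'\cup W,\qquad X'\cap W=W\cap E,\qquad X'\cap\gamma=\emptyset.
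\end{align*}
Choose an essential loop $\ell$ that misses $X$. The systems $\cE_\gamma$ on $X'$ and $\cE_\ell$ on $W$ both restrict to $\cE$ on $X'\cap W$. They therefore glue to a local system $\cM$ on all of $X$, including the points of $\gamma\cap X$. Two excisions give
\begin{align*}
H^1(X\setminus\gamma,W\setminus\gamma;\cE_\gamma)\cong H^1(X',X'\cap W;\cE_\gamma)\cong H^1(X,W;\cM).
\end{align*}
Since $W\subset V$, the restriction of every class in $H$ comes from this group. Its dimension is at most $\dim H^0(W;\cM)+\dim H^1(X;\cM)$. The first term is $O(dD)$. So is the second, by~\eqref{pairs} and by~\eqref{cech} applied to the simply connected balls that make up $X$. This proves the claim.

\step{Step 5: Conclusion.} A rectifiable curve does not separate a connected open subset of $S^3$. Hence, by~\eqref{pairs}, the sets $(X_a\cap X_b)\setminus\gamma$ with $a<b$ have $O(D)$ components in total. By~\eqref{cech}, the classes in $H$ that vanish on every $X_k\setminus\gamma$ form a space of dimension $O(dD)$. By Step~4 this space has codimension $O(dD)$ in $H$. Now~\eqref{H} completes the proof.
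\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $U$ be a tubular neighborhood of $J$ and let $U_0$ be its interior. We prove that $\delta(\gamma)\geq cn$ for every rectifiable simple closed curve $\gamma\subset U_0$ whose winding number has absolute value at least two. Condition~(i) of Proposition~\ref{P} holds for such a curve.

The group $\pi_1(E)$ is the product of the groups $\Gamma_1,\dots,\Gamma_n$ of the summands, amalgamated over a common meridian $\mu$. By a theorem of Kronheimer and Mrowka~\cite[Corollary~7.17]{KM}, the group of every nontrivial knot has an irreducible representation in $SU(2)$ that sends a given meridian to $\operatorname{diag}(i,-i)$. These representations of the $\Gamma_a$ combine to a representation $\rho$ of $\pi_1(E)$. Let $\cE$ be the local system with fiber $\mathfrak{sl}_2(\mathbf C)$ and holonomy $\operatorname{Ad}\rho$.

The preferred longitude $\lambda$ commutes with $\mu$, so $\rho(\lambda)$ is diagonal. Let $\ell\subset U_0$ be a loop with winding number $k\neq0$, and choose a diagonal $P\in SU(2)$ with $P^k=\rho(\mu)$. Writing $\theta$ for the winding number, the homomorphism
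\begin{align*}
x\longmapsto P^{\lk(x,\ell)}\rho(\lambda)^{\theta(x)}
\end{align*}
on $H_1(U\setminus\ell)$ agrees with $\rho$ on $\mu$ and $\lambda$. It therefore extends $\cE$ over $S^3\setminus\ell$, which is condition~(ii).

Let $v_1,\dots,v_n\in\mathfrak{sl}_2(\mathbf C)$ be diagonal matrices. The cocycles $x\mapsto\operatorname{Ad}\rho(x)v_a-v_a$ on the groups $\Gamma_a$ vanish on $\mu$, so they combine to a cocycle on $\pi_1(E)$. If it is the coboundary of $v$, then $v-v_a$ is fixed by $\Gamma_a$, and $v_a=v$ for all $a$ by irreducibility. Hence $\dim H^1(E;\cE)\geq n-1$. Proposition~\ref{P} and $\delta(\gamma)\geq1$ give $n=O(\delta(\gamma))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T1}(b)]
It suffices to find, for every $m\geq1$, a hyperbolic knot $K_m$ with $\crn(K_m)=O(m)$ and $m=O(\delta(K_m))$. The finitely many small values of $n$ are covered by the figure-eight knot.

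Following Myers, call a compact connected orientable $3$-manifold \emph{excellent} if it is Haken, boundary-irreducible, anannular, atoroidal and not a ball. A knot with excellent exterior is hyperbolic by Thurston's theorem~\cite{Th}. We use two results from~\cite[Theorem~1.1 and Lemma~2.1]{My}. First, in a compact connected orientable $3$-manifold without spherical boundary components, every knot or proper arc is homotopic, relative to its endpoints, to one with excellent exterior. Second, suppose that a connected orientable $3$-manifold is obtained by gluing excellent manifolds along boundary subsurfaces whose components have negative Euler characteristic. If these subsurfaces and the remaining parts of the boundaries are incompressible in the manifolds being glued, then the result is excellent.

Let $p,p'$ be distinct interior points of a disc $\Delta$. In $\Delta\times[0,1]$ join $(p,0)$ to $(p,1)$ by an arc tied in a trefoil. In its exterior, join $(p',0)$ to $(p',1)$ by an arc with excellent exterior. Stack $m$ copies of this tangle to get two arcs in $\Delta\times[0,m]\subset S^3$. Their exterior $F_m$ in $\Delta\times[0,m]$ consists of $m$ excellent manifolds glued along pairs of pants. The boundary curves of these pants are essential in the incompressible genus two boundaries of the blocks, so $F_m$ is excellent. The closure $U$ of $S^3\setminus F_m$ is a ball with two handles. A curve $J$ that runs once over the first handle and closes up trivially is the sum of $m$ trefoils.

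We now fix a pattern, independent of $m$, in an abstract ball $U^*$ with two handles. Let $N$ be a tubular neighborhood of the curve corresponding to $J$. In the exterior of $N$ in $U^*$, choose an arc with excellent exterior that is homotopic, relative to its endpoints, to an arc in $\partial N$. Let $U_1$ be the union of $N$ and a neighborhood of this arc. It is a handlebody of genus two, and the image of $H_1(U_1)\to H_1(U^*)$ is generated by the core of $N$. In $U_1$ choose a knot with excellent exterior that is homotopic to twice this core.

Identify $U^*$ with $U$, framing the handles in the same way in every block. Let $K_m$ be the image of the knot and $U_0$ the image of the interior of $U_1$. The exterior of $K_m$ consists of three excellent manifolds glued along closed surfaces of genus two, so $K_m$ is hyperbolic. The pattern can be arranged to pass over each handle in a fixed number of parallel strands. Then every block contributes the same number of crossings, and the rest of the diagram does not depend on $m$. Thus $\crn(K_m)=O(m)$.

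Condition~(i) of Proposition~\ref{P} holds with $w=2$. Let $s=\exp(i\pi/3)$, and let $\cE$ be the local system of rank one with holonomy $s^{\lk(\cdot,J)}$. An essential loop $\ell\subset U_0$ is homologous in $U$ to $kJ$ for some $k\neq0$. If $t^k=s$, then $t^{\lk(\cdot,\ell)}$ defines the extension required in~(ii).

The exterior of $J$ is obtained from $F_m$ by filling in a neighborhood of an arc. So $\pi_1(E)$ surjects onto
\begin{align*}
\Gamma=\pi_1(S^3\setminus J)=\langle x,y_1,\dots,y_m\mid xy_ax=y_axy_a\text{ for all }a\rangle,
\end{align*}
and the first cohomology of $\Gamma$, with each generator acting by $s$, injects into $H^1(E;\cE)$. A cocycle $z$ with $z(x)=0$ respects the $a$-th relation exactly when $(s^2-s+1)z(y_a)=0$, which always holds. Since $s\neq1$, no nonzero cocycle of this kind is a coboundary. Hence $\dim H^1(E;\cE)\geq m$, and Proposition~\ref{P} gives $m=O(\delta(K_m))$.
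\end{proof}

\begin{proof}[Proof of Corollary~\ref{C}]
Let $S$ be the solid torus and let $D$ be the distortion of $\partial S$. Given $x,y\in S$, replace each excursion of the segment $[x,y]$ outside $S$ by a shortest path on $\partial S$. This shows that the inner metric of $S$ satisfies $d_S(x,y)\leq D|x-y|$.

Let $\gamma$ be a shortest noncontractible loop in $S$. Between any two of its parameters, the shorter arc of $\gamma$ is a shortest path in $S$. Otherwise a shortcut would split $\gamma$ into two shorter loops, one of them noncontractible. So $\gamma$ is simple and $\delta(\gamma)\leq D$. Now $S$ lies in the interior of a solid torus with core $J$, and the winding number of $\gamma$ there is a nonzero multiple of $w$. The proof of Theorem~\ref{T2} gives $\delta(\gamma)\geq cn$.
\end{proof}

Our examples are built around connected sums with many summands, and the argument needs a handlebody in which the knot is a proper multiple of a homology class. It says nothing about knots without such a structure, which leaves the following open.

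\begin{question}
Can the knots in Theorem~\ref{T1}(b) be chosen alternating? Can they be chosen with bounded bridge number?
\end{question}

\end{document}
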